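\documentclass[12pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}
\newtheorem*{MainLemma}{The Main Lemma}
\newtheorem*{ReedConjecture}{Reed's Conjecture}
\newtheorem*{TheoremA}{Theorem A}
\newtheorem*{TheoremB}{Theorem B}
\newtheorem*{HaxellLemma}{Haxell's Lemma}

\theoremstyle{definition}
\newtheorem*{Notation}{Notation}
\newtheorem*{SwapDigraph}{Swap Digraph}
\newtheorem*{Routes}{Routes}
\newtheorem*{SparseSets}{Sparse Sets}

\theoremstyle{remark}
\newtheorem*{observation}{Observation}

\title{On coloring within an additive constant of Reed's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We show that Reed's conjecture is true up to an additive constant whenever the clique number is a fixed positive fraction of the maximum degree. More precisely, every graph with an edge satisfies $\chi \leq \frac{\omega + \Delta + 1}{2} + C(\Delta/\omega)^8$ for an absolute constant $C$. The same holds for King's local strengthening of the conjecture: a graph with $\chi \geq (\frac12 + \varepsilon)\Delta$ has a vertex $v$ with $d(v) + \omega(v) \geq 2\chi - O(\varepsilon^{-8})$. For each fixed $\varepsilon$, the error depends on neither the degree nor the order of the graph.
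\end{abstract}

\section{Introduction}
\begin{Notation}
Graphs are finite and simple. We write $\chi$, $\omega$ and $\Delta$ for the chromatic number, clique number and maximum degree. For a vertex $v$, we write $d(v)$ for its degree and $\omega(v)$ for the size of a largest clique containing it.
\end{Notation}

Our results all come from one coloring lemma.

\begin{MainLemma}
There is an absolute constant $C$ with the following property. Let $G$ be a graph, let $0 < s \leq \Delta$, and let $k$ be an integer such that
\[2k \geq d(v) + \max\{\omega(v), s\} + 2\]
for every vertex $v$. Then $\chi \leq k + C(\Delta/s)^8$.
\end{MainLemma}

The lemma is aimed at a problem of Reed \cite{Reed}.

\begin{ReedConjecture}
The inequality $\chi \leq \left\lceil \frac{\omega + \Delta + 1}{2}\right\rceil$ holds for all graphs.
\end{ReedConjecture}

Reed verified this when $\Delta$ is large and $\omega \geq (1 - 10^{-8})\Delta$. He deduced that $\chi \leq \lceil (1-\epsilon)(\Delta+1) + \epsilon\omega \rceil$ for some $\epsilon > 0$; the conjecture asks for $\epsilon = \frac12$. Rabern \cite{Rabern} found an independent set meeting all maximum cliques when $\omega \geq \frac34(\Delta+1)$, which excludes a minimum counterexample from that range. King \cite{King} extended this to $\omega > \frac23(\Delta+1)$, and King and Reed \cite{KingReed} used the extension to simplify Reed's proof. After work of Bonamy, Perrett and Postle \cite{BPP} and of Delcourt and Postle \cite{DP}, the best published value for large $\Delta$ is $\epsilon = 0.119$, due to Hurley, de Joannis de Verclos and Kang \cite{HJK}. For a fixed ratio $\omega/\Delta < 1$, their bound exceeds Reed's by a linear function of $\Delta$. We reduce the excess to a constant.

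\begin{TheoremA}
There is an absolute constant $C$ such that every graph with an edge satisfies
\[\chi \leq \frac{\omega + \Delta + 1}{2} + C\left(\frac{\Delta}{\omega}\right)^8.\]
\end{TheoremA}

King \cite{KingThesis} conjectured that $\omega + \Delta$ may be replaced in Reed's bound by the maximum of $d(v) + \omega(v)$. This is known for quasi-line graphs \cite{CKPS}; see also Kelly and Postle \cite{KP}. Any counterexample to either conjecture has $\chi > \frac12\Delta$. The next theorem gives King's bound up to a constant as soon as $\chi/\Delta$ is bounded away from $\frac12$.

\begin{TheoremB}
There is an absolute constant $C$ such that, for $0 < \varepsilon \leq \frac12$, every graph with $\chi \geq (\frac12 + \varepsilon)\Delta$ has a vertex $v$ with
\[d(v) + \omega(v) \geq 2\chi - C\varepsilon^{-8}.\]
In particular, it has a clique of size at least $2\chi - \Delta - C\varepsilon^{-8}$.
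\end{TheoremB}

\begin{observation}
Replacing each vertex of a $5$-cycle by $K_t$ gives $\Delta = 3t-1$, $\omega = 2t$ and $\chi = \lceil 5t/2 \rceil$, so both theorems are sharp apart from the additive constant. We do not remove this constant, and so we do not prove the conjecture itself. The constant also grows as $\omega/\Delta \to 0$. With no assumption on $\omega$, The Main Lemma with $s = \Delta^{8/9}$ gives an error of $O(\Delta^{8/9})$. We have not optimized the exponent $8$.
\end{observation}

The proof moves uncolored vertices by swapping them with uniquely colored neighbors. These moves are in the spirit of Rabern's lonely paths \cite{Lonely}. The count that supplies them is the one behind Fajtlowicz's bound on the independence number \cite{Fajtlowicz} and the fractional form of Reed's conjecture \cite{MolloyAndReed}. We also use the Margulis--Russo formula (see \cite{Russo}), and an augmenting argument modeled on Haxell's \cite{Haxell}, with growing layers as in Annamalai \cite{Annamalai} and Graf and Haxell \cite{GrafHaxell}. As in \cite{Rabern}, the last step is an independent transversal.

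\section{Proof of The Main Lemma}
Fix $G$, $s$ and $k$, and put $R = \Delta/s \geq 1$. All constants implied by $O(\cdot)$ are absolute. Since $\chi \leq \Delta + 1$, we may assume that $k \leq \Delta$ and that $s \geq C_0R^3$ for a large absolute constant $C_0$.

A \emph{coloring} will be a proper partial coloring with colors $1, \ldots, k$. It is \emph{optimal} if it leaves as few vertices uncolored as possible. Write $X(\phi)$ for the set of vertices left uncolored by $\phi$. We will find an optimal coloring for which this set has chromatic number $O(R^8)$.

There are four lemmas. The first two show that a set of uncolored vertices can be moved to many places. The third reaches these places using few swaps in total. The fourth uses this to spread out the uncolored vertices.

\begin{SwapDigraph}
Let $\phi$ be an optimal coloring. Its swap digraph has vertex set $V(G) \cup \{*\}$. For each $v \in V(G)$ and each color $c$ other than the color of $v$, we add arcs \emph{of color $c$} as follows. If $v$ has exactly one neighbor $u$ colored $c$, add an arc $v \to u$. If $v$ has no such neighbor, add two parallel arcs $v \to *$.
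\end{SwapDigraph}

No arc enters an uncolored vertex. Let $n_c(v)$ be the number of neighbors of $v$ colored $c$, and put $\sigma(v) = \sum_c \max\{n_c(v) - 2, 0\}$. The out-degree of $v$ satisfies $d^+(v) \leq 2\Delta$ and
\begin{equation}\label{outdegree}
d^+(v) \geq 2(k-1) - d(v) + \sigma(v) \geq \max\{\omega(v), s\} + \sigma(v).
\end{equation}

\begin{Routes}
Two arcs \emph{conflict} if they have the same color and their tails are adjacent in $G$. A \emph{route} is a directed path $v_0v_1 \cdots v_m$ avoiding $*$, with $m \geq 0$, such that $v_0$ is uncolored and no two arcs conflict. To \emph{shift} the route, give $v_{i-1}$ the color $\phi(v_i)$ for $1 \leq i \leq m$ and uncolor $v_m$. An arc $e$ with head in $G$ \emph{bars} an arc $e'$ if the two conflict or have the same head. A set of arcs bars $e'$ if one of its members does.
\end{Routes}

Shifting a route gives another optimal coloring, and changes only the color classes of the colors of its arcs. An arc bars at most two arcs with any given tail, and at most $4\Delta$ arcs in all.

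Suppose that a route $\pi$ ends at $v$ and does not bar an arc $e$ leaving $v$. Then $\pi + e$ is a route. Indeed, the head of $e$ is not on $\pi$. It is not $*$ either, since otherwise we could shift $\pi$ and then color $v$, contrary to optimality.

In Lemmas \ref{Linkage}, \ref{Flow} and \ref{FewArcs}, we fix an optimal coloring $\phi$ and put $X = X(\phi)$. The \emph{label} $\lambda(v)$ of a colored vertex is its color. Each uncolored vertex gets a new label of its own. Put $L = \lceil \log_{3/2}(2R) \rceil$, so that $L = O(R)$.

Our first lemma finds a set whose vertices can be uncolored two at a time, and which is nearly closed in the swap digraph.

\begin{lem}\label{Linkage}
For every $B \subseteq V(G)$ there is a set $Z$ with $X \subseteq Z \subseteq V(G)$ such that the following hold.
\begin{enumerate}
\item[(a)] Let $y, z \in Z$ have different labels, and let $Q$ be a set of at most $L+1$ colors containing neither label. Then some optimal coloring leaves both $y$ and $z$ uncolored and has the same color class as $\phi$ for each color in $Q$.
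\item[(b)] Every colored vertex of $Z$ has in-neighbors in $Z$ with at least $L+3$ different labels.
\item[(c)] There are $O(L|B|)$ pairs $(u, a)$ such that $u \in B - Z$ and $u$ has an in-neighbor in $B \cap Z$ with label $a$.
\end{enumerate}
\end{lem}
\begin{proof}
For a set $S$ of labels, say that $S$ \emph{reaches} $v$ if some route ends at $v$ and has the labels of all its other vertices in $S$. Let $S$ contain each label independently with probability $p$, and put
\begin{align*}
g(v) &= \Pr(S \text{ reaches } v),\\
I(v,a) &= \Pr(S \cup \{a\} \text{ reaches } v) - \Pr(S - \{a\} \text{ reaches } v) \geq 0.
\end{align*}
The Margulis--Russo formula states that $\frac{d}{dp}g(v) = \sum_a I(v,a)$. By the mean value theorem we may therefore fix $0 < p < 1/(4L+8)$ with
\begin{equation}\label{influence}
\sum_{v \in B}\sum_a I(v,a) \leq (4L+8)|B|.
\end{equation}

Let $v \to u$ be an arc of color $c$ with $u \neq *$. If $S - \{c\}$ reaches $v$, then the witnessing route has no vertex colored $c$, so it extends to $u$. In that case $S \cup \{\lambda(v)\}$ reaches $u$. Hence
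\begin{equation}\label{lipschitz}
g(v) - g(u) \leq I(v,c) + I(u,\lambda(v)).
\end{equation}

Choose $\tau$ uniformly from $(\frac34, 1)$ and put $Z_0 = \{v : g(v) > \tau\}$. Then $X \subseteq Z_0$. By \eqref{lipschitz}, the probability that a pair $(u,a)$ is counted in (c) for $Z_0$ is at most
\[4I(u,a) + 4\sum_v I(v,\phi(u)),\]
where $v$ runs over the in-neighbors of $u$ in $B$ with label $a$. The pair $(u,a)$ is determined by $v$ and $\phi(u)$. So by \eqref{influence} we may fix $\tau$ such that at most $8(4L+8)|B|$ pairs are counted.

Starting from $Z_0$, repeatedly delete a colored vertex whose in-neighbors in the current set have at most $L+2$ labels. Let $Z$ be what remains. Then (b) holds. Each deleted vertex of $B$ creates at most $L+2$ new pairs, so (c) holds too.

For (a), choose disjoint sets $S_1, S_2$ by independently putting each label in $S_1$ with probability $p$ and in $S_2$ with probability $p$. Each of the following events has probability less than $\frac14$: $S_1$ does not reach $y$; $S_2$ does not reach $z$; $S_1$ meets $Q \cup \{\lambda(z)\}$; $S_2$ meets $Q \cup \{\lambda(y)\}$. When none occurs, we have routes to $y$ and $z$ whose label sets are disjoint and avoid $Q$. Shift both.
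\end{proof}

The clique number enters in the second lemma. Two in-neighbors in $Z$ of a vertex must be adjacent unless they have the same color. To deal with those of the same color, we weight the arcs by a flow.

\begin{lem}\label{Flow}
Let $T, T' \subseteq V(G)$ be disjoint, let $A \subseteq X \cap T$, and let $K$ be a set of arcs with tails in $T$. Suppose that
\begin{enumerate}
\item[(a)] every arc not in $K$ with tail in $T$ has its head in $T \cup T'$;
\item[(b)] every vertex of $T'$ is the head of at most $s/10$ such arcs;
\item[(c)] every vertex of $T'$ sends at least half of its arcs to $T$.
\end{enumerate}
Then $s|A| \leq |K| + O(R^3|T|)$.
\end{lem}
\begin{proof}
Each vertex of $T'$ has at least $s/2$ neighbors in $T$, so $B = T \cup T'$ has size at most $3R|T|$. Take $Z$ from Lemma \ref{Linkage}. Call an arc \emph{active} if its tail is in $Z \cap T$, or if it goes from $Z \cap T'$ to $T$.

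We define an inflow $f(v)$ and an arc flow $x(v)$ for each $v \in V(G)$. If $v \in A$, put $f(v) = 1$. Otherwise let $f(v)$ be the sum of $x(w)$ over the active arcs $w \to v$ not in $K$. For $v \in Z \cap B$, let $x(v)$ be $\min\{1, f(v)\}$ divided by the number of active arcs leaving $v$. Put $x(v) = 0$ for all other $v$. These equations are continuous, monotone and bounded, so iterating from $x = 0$ converges to a solution.

Put $h(v) = x(v)d^+(v)$. By \eqref{outdegree} we have $x \leq 1/s$ on $T$, and so $f \leq \frac1{10}$ on $T'$ by (b). Using (c), we get for every vertex
\begin{equation}\label{hbounds}
s\,x(v) \leq h(v) \leq \min\left\{1,\ 2f(v),\ f(v) + \tfrac1{10}\right\}.
\end{equation}
We extend $x$, $f$ and $h$ to sets by summing. The main task is to show that $f \leq 1$, so that the truncation at $1$ loses no flow.

A \emph{chain} of length $i$ is a sequence $P_0, \ldots, P_i$ of monochromatic sets, with distinct colors $c_0, \ldots, c_i$, built as follows. The set $P_0$ is any single colored vertex. Given $P_0, \ldots, P_j$, let $M_j$ consist of the vertices $v \in Z$ such that $\lambda(v) \notin \{c_0, \ldots, c_j\}$ and the neighbors of $v$ colored $c_j$ form a nonempty subset of $P_j$. Partition $M_j$ into \emph{classes} according to label. Then $P_{j+1}$ may be any class with at least two vertices. We only use chains of length at most $L$. Note that $M_0$ is the set of in-neighbors in $Z$ of the vertex in $P_0$.

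We claim that any $y, z \in M_i$ with different labels are adjacent. If not, use Lemma \ref{Linkage}(a) to uncolor them while keeping the color classes of $c_0, \ldots, c_i$. Give $y$ and $z$ the color $c_i$, give all of $P_j$ the color $c_{j-1}$ for $1 \leq j \leq i$, and uncolor $P_0$. This coloring is proper and has one more colored vertex, a contradiction.

For $i \geq 1$, Lemma \ref{Linkage}(b) applied to a vertex of $P_i$ shows that $M_i$ has at least two classes. Also $|M_0| \leq \Delta$. So in all cases each class of $M_i$ has size at most $\Delta$, and
\begin{equation}\label{crude}
|M_i| \leq 2\Delta, \qquad x(M_i) \leq 2R.
\end{equation}

Next let $u$ be a colored vertex, and let $P$ be the set of its in-neighbors in $Z$ with some fixed label. We claim that
\begin{equation}\label{onelabel}
x(P) \leq 6R/s.
\end{equation}
This is clear if $|P| \leq 1$. Otherwise $\{u\}, P$ is a chain. Since $u$ is the only neighbor colored $\phi(u)$ of any vertex in $P$, every vertex of $Z$ with an arc into $P$ lies in $M_1 \cup \{u\}$. Each has just one arc into $P$. Thus $f(P) \leq 2R + 1$, and \eqref{onelabel} follows from \eqref{hbounds}.

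Let $m_i$ be the maximum of $x(M_i)$ over all chains of length $i$, or $0$ if there are none. We show that
\begin{equation}\label{growth}
\text{if } i < L \text{ and } m_i > 1, \text{ then } m_{i+1} \geq \tfrac32 m_i.
\end{equation}
Fix a chain attaining $m_i$ and write $M = M_i$. Let $P$ be a class of $M$ with $|P| \geq 2$, and extend the chain by $P$. Let $J_P$ be the set of vertices of $M_{i+1}$ with an arc into $P$. Any other in-neighbor in $Z$ of a vertex of $P$ has one of at most $L+1$ labels. Applying \eqref{onelabel} at each vertex of $P$ gives
\[f(P) \leq x(J_P) + 6R(L+1)|P|/s.\]
Since $s \geq C_0R^3$, it follows from \eqref{hbounds} and \eqref{crude} that
\begin{equation}\label{class}
x(P) \leq \tfrac1{10}, \qquad h(P) \leq x(J_P) + \tfrac15|P|.
\end{equation}

Let $E_P$ be the set of vertices of $M - P$ that have a neighbor outside $P$ with the color of $P$. Every vertex of $M - P - E_P$ lies in $M_{i+1}$. None lies in $J_P$, since each is adjacent to all of $P$. Hence
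\begin{equation}\label{next}
x(J_P) \leq m_{i+1} - x(M - P) + x(E_P).
\end{equation}

Say that $M$ has $q$ classes, of which $t$ have at least two vertices. The sums below are over these $t$ classes. Each $y \in M$ has $\omega(y) \geq q$. Each such class $P$ not containing $y$ contributes $|P| - 2$ to $\sigma(y)$, and at least one more if $y \in E_P$. Thus \eqref{outdegree} gives
\[h(M) \geq qm_i + \sum_P \big[(|P|-2)x(M-P) + x(E_P)\big].\]
In the other direction, \eqref{hbounds}, \eqref{class} and \eqref{next} give
\[h(M) \leq q - t + \sum_P \big[m_{i+1} - x(M-P) + x(E_P) + \tfrac15|P|\big].\]
Since $x(M-P) \geq m_i - \frac1{10} > \frac15$ and $|P| \geq 2$, we obtain
\begin{align*}
qm_i &\leq q - t + \sum_P \big[m_{i+1} - (|P|-1)x(M-P) + \tfrac15|P|\big]\\
&\leq q - t + t\left(m_{i+1} - m_i + \tfrac12\right).
\end{align*}
As $m_i > 1$, this forces $t > 0$ and $m_{i+1} \geq 2m_i - \frac12$. This proves \eqref{growth}.

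If $m_0 > 1$, then \eqref{growth} gives $m_L > 2R$, contradicting \eqref{crude}. So $m_0 \leq 1$, and hence $f \leq 1$. Each $v \in Z \cap B$ therefore sends out exactly $f(v)$ along its active arcs. Summing over $Z \cap B$, we see that $|A|$ equals the total flow on the active arcs that are in $K$ or have their heads in $B - Z$. By Lemma \ref{Linkage}(c) and \eqref{onelabel},
\[|A| \leq |K|/s + O(L|B|) \cdot 6R/s,\]
and the lemma follows.
\end{proof}

Later we will need to keep many routes intact while recoloring elsewhere. We can only afford this if the routes share most of their arcs, which the third lemma arranges. Given $A \subseteq X$ and a set $F_0$ of arcs with heads in $G$, call a route \emph{admissible} if it starts in $A$ and $F_0$ bars none of its arcs.

\begin{lem}\label{FewArcs}
There is an absolute constant $C_1$ such that the following holds. Suppose that $N \geq s$ and
\[|A| \geq C_1\left(R|F_0| + R^3N/s\right).\]
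Then there is a set $F$ of at most $C_1N/s$ arcs such that at least $N$ vertices are ends of admissible routes with at most three arcs outside $F$.
\end{lem}
\begin{proof}
We grow a vertex set $T$ and an arc set $F$. When a vertex $v$ enters $T$, it is permanently given an admissible route $\pi_v$ ending at $v$, an integer \emph{level} $\ell(v) \geq 3$ with $|\pi_v - F| \leq \ell(v)$, and a set of \emph{good} arcs leaving $v$. If $\ell(v) = 3$, an arc $e$ is good when $\pi_v + e$ is an admissible route. Initially $F$ is empty and $T = A$, with trivial routes and all levels equal to $3$.

For $w \in T$, let $\Gamma(w)$ be the set of vertices outside $T$ that are ends of admissible routes extending $\pi_w$ by at most three arcs. This set can only shrink. To \emph{expand} $w$, add the arcs of $\pi_w$ to $F$, and add all of $\Gamma(w)$ to $T$ with these routes and level $3$. While $|T| < 2N$, apply the first of the following rules that is available.

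\begin{enumerate}
\item If some $w \in T$ has $|\Gamma(w)| \geq \ell(w)s/200$, expand $w$.
\item If for some $w \in T$ there are at least $s/20$ vertices $w' \in T$ with $\ell(w') \geq \ell(w)$ and $|\Gamma(w) \cap \Gamma(w')| \geq s/200$, expand $w$.
\item If some $a \notin T$ is the head of at least $s/10$ good arcs, let $W(a)$ be the set of their tails and choose $w \in W(a)$ of least level. Add $a$ to $T$ with $\pi_a = \pi_w + wa$ and $\ell(a) = \ell(w) + 1$. If $\ell(a) > s/200$, no arc leaving $a$ is good. Otherwise $e$ is good when $\pi_a + e$ is an admissible route and $\pi_{w'} + w'a + e$ is an admissible route for at least nine tenths of the vertices $w' \in W(a)$.
\end{enumerate}

Whenever neither of the first two rules is available, we claim that
\begin{enumerate}
\item[(i)] each $a \in T$ has fewer than $s/40$ good arcs with heads outside $T$;
\item[(ii)] if $a \to b$ is good, then fewer than $s/4$ arcs leaving $b$ both have their heads outside $T$ and are not barred by $F_0 \cup F$.
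\end{enumerate}
In (ii), arcs to $*$ are included.

If $\ell(a) = 3$, then $|\Gamma(a)| < 3s/200$. This gives (i). It also gives (ii), because $\pi_a + ab$ has at most four arcs outside $F$ and so bars at most eight of the arcs in question.

Now let $\ell(a) > 3$. There is no set $J$ with $|J| \geq s/40$ such that at least $s/20$ vertices $w$ have $|\Gamma(w) \cap J| \geq \frac34|J|$, since Rule 2 would apply to one of them of least level. If (i) fails, let $J$ be the set of heads of the arcs in question. On average over $w \in W(a)$, the set $\Gamma(w)$ misses at most a tenth of $J$. So at least three fifths of these sets miss at most a quarter of $J$, a contradiction.

If (ii) fails, let $E$ be the set of arcs in question and $J$ the set of their heads in $G$. For at least nine tenths of the $w \in W(a)$, the route $\pi_w + wa + ab$ is admissible. Since $w$ has a good arc, $\ell(w) \leq s/200$. So this route bars at most $2(s/200 + 2) \leq |E|/4$ arcs of $E$. The other arcs of $E$ extend it and have distinct heads. Thus $|\Gamma(w) \cap J| \geq \frac34|E| \geq \frac34|J|$ and $|J| \geq 3s/16$, again a contradiction. This proves (i) and (ii).

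By (i), each vertex lies in fewer than $s/40$ of the sets $W(a)$. Let $t_j$ be the number of vertices of level at least $j$. Double counting gives $t_{j+1} \leq t_j/4$ for $j \geq 3$. So at all times at least three quarters of $T$ has level $3$, and
\begin{equation}\label{levels}
\sum_{v \in T} \ell(v)^2 = O(|T|).
\end{equation}

Expanding $w$ adds at most $\ell(w)$ arcs to $F$. Under Rule 1 this is at most $200/s$ per new vertex of $T$. Under Rule 2 we pay for it by charging $20\ell(w')/s$ to each of the vertices $w'$. When $w'$ is charged, $|\Gamma(w')|$ is less than $\ell(w')s/200$ and drops by at least $s/200$. So $w'$ is charged at most $\ell(w')$ times. By \eqref{levels}, at all times
\begin{equation}\label{cost}
|F| = O(|T|/s).
\end{equation}

Suppose that the process gets stuck with $|T| < 2N$. Let $K$ consist of the arcs with tails in $T$ that are not good, together with the good arcs whose head is outside $T$ and has more than $s/4$ outgoing arcs barred by $F_0 \cup F$. Let $T'$ be the set of heads outside $T$ of the remaining good arcs. By (ii) and the failure of Rule 3, the hypotheses of Lemma \ref{Flow} hold.

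We bound $|K|$. The set $F_0 \cup F$ bars at most $4\Delta(|F_0| + |F|)$ arcs. The same number bounds the good arcs in $K$, since each head outside $T$ receives fewer than $s/10$ good arcs. It remains to count the arcs leaving each $a \in T$ that are neither good nor barred by $F_0 \cup F$. If $\ell(a) = 3$, there are at most six. If $\ell(a) > s/200$, there are at most $2\Delta \leq 400R\ell(a)$. Otherwise there are at most
\[2\ell(a) + \frac{20}{|W(a)|}\sum_{w \in W(a)} (\ell(w) + 1).\]
Recall that $|W(a)| \geq s/10$ and that each $w$ lies in fewer than $s/40$ of these sets. So by \eqref{levels} the total over all $a$ is $O(R|T|)$. With \eqref{cost} we get $|K| = O(\Delta|F_0| + R|T|)$. Now Lemma \ref{Flow} gives $|A| = O(R|F_0| + R^3N/s)$, which is false if $C_1$ is large.

Hence the process ends with $|T| \geq 2N$, and at least $N$ vertices have level $3$. If any step was taken, then before the last one $|F| = O(N/s)$ by \eqref{cost}. A vertex of level $j \geq 4$ present at that time forces $t_{j-1} \geq s/10$, and so $4^{j-4}s/10 < 2N$. Thus the last step also adds only $O(N/s)$ arcs.
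\end{proof}

Put $C_2 = 84C_1 + 6$ and $D = \lceil C_3R^6 \rceil$, where $C_3$ is an absolute constant that is large in terms of $C_1$ and $C_2$.

\begin{SparseSets}
Let $Y \subseteq V(G)$. A vertex is \emph{full} for $Y$ if it has at least $D$ neighbors in $Y$. It is \emph{open} for $Y$ if at most $s/20$ of its neighbors are full for $Y$. The set $Y$ is \emph{sparse} if it can be ordered so that each of its vertices is open for the set of its predecessors. A \emph{state} is a pair $(\phi, Y)$ with $\phi$ optimal and $Y$ a sparse subset of $X(\phi)$.
\end{SparseSets}

Subsets of sparse sets are sparse. Let $(\phi, Y)$ be a state, $B$ a set of vertices, and $F$ a set of arcs for $\phi$ with heads in $G$. A state $(\phi', Y')$ is a \emph{$(B,F)$-variant} of $(\phi, Y)$ if
\begin{itemize}
\item $X(\phi') - Y' = X(\phi) - Y$ and $Y' \cap B \subseteq Y$;
\item every arc of $F$ is an arc of the same color for $\phi'$;
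\item every vertex of $Y$ that is the tail of an arc of $F$ lies in $Y'$.
\end{itemize}
This relation is reflexive and transitive, and it persists when $B$ and $F$ are replaced by subsets. It implies $|Y'| = |Y|$.

Call a sequence $v_1, \ldots, v_t$ of distinct vertices \emph{scattered} if each $v_i$ has at most $s/40$ neighbors in $\bigcup_{j<i} N(v_j)$.

\begin{lem}\label{Clearing}
Let $(\phi, Y)$, $B$ and $F$ be as above, and let $v_1, \ldots, v_t$ be scattered, with $t \geq 1$. If $|B| \leq \Delta t$ and $|F| \leq C_2R^2t$, then $(\phi, Y)$ has a $(B,F)$-variant $(\phi', Y')$ such that some $v_i$ is open for $Y'$.
\end{lem}
\begin{proof}
Put $n = |V(G)|$. We use downward induction on $t$; the statement is vacuous for $t > n$. Put $U = \bigcup_i N(v_i)$ and $w(v) = |N(v) \cap U|$. Choose a $(B,F)$-variant $(\phi_1, Y_1)$ minimizing
\[\Phi(Y_1) = \sum_{y \in Y_1} (n+1)^{w(y)},\]
and suppose that no $v_i$ is open for $Y_1$.

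Since the sequence is scattered, at least $st/40$ vertices of $U$ are full for $Y_1$. For $1 \leq j \leq \Delta$, put $B_j = \{v : w(v) \geq j\}$. Counting edges at $U$ gives
\[\sum_j |Y_1 \cap B_j| \geq \frac{Dst}{40}, \qquad \sum_j \left(\frac{|B_j|}{\Delta} + 3t\right) \leq 4\Delta t.\]
So we may fix $j$ such that $t' = \lceil |B_j|/\Delta \rceil + 2t$ satisfies
\[|Y_1 \cap B_j| \geq \frac{Dt'}{160R}.\]
Put $B' = B \cup B_j$, so that $|B'| \leq \Delta t'$. Let $A$ consist of the vertices of $Y_1 \cap B_j$ that are not tails of arcs of $F$. Since $C_3$ is large,
\[|A| \geq \frac{Dt'}{160R} - C_2R^2t \geq C_1\left(R|F| + 42R^5t'\right).\]
We may therefore apply Lemma \ref{FewArcs} to $\phi_1$, with $F_0 = F$ and $N = 42R^2st' = 42R\Delta t'$.

From the ends of the resulting routes, greedily choose a scattered sequence of $t'$ vertices outside $B'$. This is possible because, at each step, at most $40R\Delta t'$ vertices have more than $s/40$ neighbors in the union of the earlier neighborhoods, and fewer than $2\Delta t'$ vertices are in $B'$ or already chosen. Let $F'$ consist of $F$ and the arcs of the routes to the chosen vertices. Since $t \leq t'/2$,
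\[|F'| \leq C_2R^2t + 42C_1R^2t' + 3t' \leq C_2R^2t'.\]

By induction, $(\phi_1, Y_1)$ has a $(B',F')$-variant $(\phi_2, Y_2)$ such that one of the chosen vertices, say $v$, is open for $Y_2$. Its route starts at some $y \in A$, and has at least one arc since $v \notin B_j$. So $y \in Y_2$, and it is still a route for $\phi_2$. Shift it to obtain $\phi_3$, and put $Y_3 = (Y_2 - \{y\}) \cup \{v\}$. Ordering $v$ last shows that $(\phi_3, Y_3)$ is a state.

No arc of the shifted route is barred by $F$. So each arc of $F$ keeps the color of its head, and no other neighbor of its tail receives that color. Also $y$ is not the tail of an arc of $F$, and $v \notin B$. Thus $(\phi_3, Y_3)$ is a $(B,F)$-variant of $(\phi, Y)$. But $Y_3 \cap B_j$ is a proper subset of $Y_1 \cap B_j$, and so
\[\Phi(Y_3) \leq \Phi(Y_1) - (n+1)^j + n(n+1)^{j-1} < \Phi(Y_1).\]
This contradicts the choice of $(\phi_1, Y_1)$.
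\end{proof}

To finish we use the following result from \cite{Haxell}.

\begin{HaxellLemma}
If the vertices of a graph $H$ are partitioned into nonempty sets, each of size at least $2\Delta(H)$, then some independent set of $H$ contains a vertex from every set.
\end{HaxellLemma}

\begin{proof}[Proof of The Main Lemma]
Choose a state $(\phi, Y)$ with $|Y|$ maximum. If there is $r \in X(\phi) - Y$, apply Lemma \ref{Clearing} with $t = 1$, $v_1 = r$ and $B = F = \emptyset$. In the resulting state, $r$ is still uncolored and outside $Y'$, and it can be added to $Y'$. This is a contradiction, so $Y = X(\phi)$.

Fix an ordering witnessing that $Y$ is sparse. For $y \in Y$, let $S_y$ be the set of neighbors of $y$ that are not full for the predecessors of $y$. Then $|N(y) - S_y| \leq s/20$, and every vertex lies in at most $D$ of the sets $S_y$. Following Lov\'asz \cite{Lovasz}, partition $Y$ into $\lceil 8R \rceil$ parts so as to minimize the number of edges inside parts. Each part then induces a subgraph of maximum degree at most $s/8$.

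Put $b = \lceil 8RD \rceil$. We treat the parts one at a time, keeping the coloring optimal. Each part will be exchanged for a $b$-colorable set of uncolored vertices, and all other uncolored vertices will stay uncolored.

Let $Y^*$ be the current part, and work in the swap digraph of the current coloring. By optimality, no $y \in Y^*$ has an arc to $*$. So at least $s/2$ of its arcs end in $S_y$. Let $V_y$ be the set of pairs $(e,i)$, where $e$ is such an arc and $1 \leq i \leq b$. Form a graph $H$ on the union of the sets $V_y$ by joining $(e,i)$ and $(e',i')$ from different sets if $e$ and $e'$ conflict, or if $i = i'$ and the heads of $e$ and $e'$ are adjacent. Then
\[\Delta(H) \leq \frac{bs}{8} + \Delta D \leq \frac{bs}{4} \leq \frac{|V_y|}{2}\]
for every $y \in Y^*$. Haxell's Lemma gives an independent set with one pair from each $V_y$.

The chosen arcs do not conflict, so we may give each tail the color of its arc and uncolor all the heads. By optimality the heads are distinct, and the new coloring is optimal. The second coordinates of the chosen pairs properly color the heads with $b$ colors.

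After all parts are treated, the uncolored vertices can be colored with $\lceil 8R \rceil b = O(R^8)$ new colors. Hence $\chi \leq k + O(R^8)$.
\end{proof}

\section{Proofs of Theorems A and B}
In this section $C$ is the constant of The Main Lemma. It only remains to choose $s$ and $k$.

\begin{proof}[Proof of Theorem A]
If $\omega = \Delta + 1$, the result follows from $\chi \leq \Delta + 1$. Otherwise take $s = \omega$ and $k = \lceil (\omega + \Delta)/2 \rceil + 1$. The Main Lemma gives
\[\chi \leq \frac{\omega + \Delta + 1}{2} + 1 + C\left(\frac{\Delta}{\omega}\right)^8 \leq \frac{\omega + \Delta + 1}{2} + (C+1)\left(\frac{\Delta}{\omega}\right)^8. \qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem B]
We may assume that $\Delta \geq 1$. Let $\gamma$ be the maximum of $d(v) + \omega(v)$, so that $\gamma > \Delta$. Take $s = \varepsilon\Delta$ and $k = \lceil \max\{\gamma, \Delta + s\}/2 \rceil + 1$. With $E = 2C\varepsilon^{-8} + 4$, The Main Lemma gives
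\[2\chi \leq \max\{\gamma, \Delta + s\} + E.\]
If $\gamma \geq \Delta + s$, we are done. Otherwise $\Delta + 2s \leq 2\chi \leq \Delta + s + E$. Then $s \leq E$, and so $2\chi \leq \gamma + 2E$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Annamalai}
C. Annamalai.
\newblock Finding perfect matchings in bipartite hypergraphs.
\newblock{\em Combinatorica,} \textbf{38}, 2018.

\bibitem{BPP}
M. Bonamy, T. Perrett, and L. Postle.
\newblock Colouring graphs with sparse neighbourhoods: bounds and applications.
\newblock{\em Journal of Combinatorial Theory, Series B,} \textbf{155}, 2022, \mbox{278--317}.

\bibitem{CKPS}
M. Chudnovsky, A. King, M. Plumettaz, and P. Seymour.
\newblock A local strengthening of Reed's $\omega$, $\Delta$, $\chi$ conjecture for quasi-line graphs.
\newblock arXiv:1109.2112.

\bibitem{DP}
M. Delcourt and L. Postle.
\newblock On the list coloring version of Reed's conjecture.
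\newblock{\em Electronic Notes in Discrete Mathematics,} \textbf{61}, 2017.

\bibitem{Fajtlowicz}
S. Fajtlowicz.
\newblock On the size of independent sets in graphs.
\newblock{\em Congressus Numerantium,} \textbf{21}, 1978.

\bibitem{GrafHaxell}
A. Graf and P. Haxell.
\newblock Finding independent transversals efficiently.
\newblock arXiv:1811.02687.

\bibitem{Haxell}
P. E. Haxell.
\newblock A note on vertex list colouring.
\newblock{\em Combinatorics, Probability and Computing,} \textbf{10}, 2001, \mbox{345--347}.

\bibitem{HJK}
E. Hurley, R. de Joannis de Verclos, and R. J. Kang.
\newblock An improved procedure for colouring graphs of bounded local density.
\newblock{\em Advances in Combinatorics,} 2022:7.

\bibitem{KP}
T. Kelly and L. Postle.
\newblock A local epsilon version of Reed's Conjecture.
\newblock arXiv:1911.02672.

\bibitem{KingThesis}
A. King.
\newblock Claw-free graphs and two conjectures on $\omega$, $\Delta$, and $\chi$.
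\newblock Ph.D. thesis, McGill University, 2009.

\bibitem{King}
A. King.
\newblock Hitting all maximum cliques with a stable set using lopsided independent transversals.
\newblock{\em Journal of Graph Theory,} \textbf{67}, 2011.

\bibitem{KingReed}
A. King and B. Reed.
\newblock A short proof that $\chi$ can be bounded $\epsilon$ away from $\Delta+1$ toward $\omega$.
\newblock{\em Journal of Graph Theory,} \textbf{81}, 2016, \mbox{30--34}.

\bibitem{Lovasz}
L. Lov\'asz.
\newblock On decomposition of graphs.
\newblock{\em Studia Sci. Math. Hungar.,} \textbf{1}, 1966, \mbox{237--238}.

\bibitem{MolloyAndReed}
M. Molloy and B. Reed.
\newblock Graph Colouring and the Probabilistic Method.
\newblock{\em Springer, Berlin,} 2002.

\bibitem{Lonely}
L. Rabern.
\newblock Coloring and the lonely graph.
\newblock arXiv:0707.1069.

\bibitem{Rabern}
L. Rabern.
\newblock On hitting all maximum cliques with an independent set.
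\newblock{\em Journal of Graph Theory,} \textbf{66}, 2011.

\bibitem{Reed}
B. Reed.
\newblock $\omega$, $\Delta$, and $\chi$.
\newblock{\em Journal of Graph Theory,} \textbf{27}, 1998, \mbox{177--212}.

\bibitem{Russo}
L. Russo.
\newblock On the critical percolation probabilities.
\newblock{\em Z. Wahrscheinlichkeitstheorie verw. Gebiete,} \textbf{56}, 1981.

\end{thebibliography}
\end{document}
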